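\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[letterpaper,margin=1.12in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title[Growth of Sobolev norms on the sphere]{Growth of Sobolev norms for the cubic nonlinear Schr\"odinger equation on the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For each \(s>1\) we construct smooth solutions of the cubic nonlinear
Schr\"odinger equation on the round two-sphere that start arbitrarily
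small in \(H^s\) and become arbitrarily large. This is the analogue on
the sphere of the theorem of Colliander, Keel, Staffilani, Takaoka and
Tao for the flat torus. The data are finite sums of zonal harmonics, and
the nonlinearity may have either sign. We adapt a recent idea of X.~Chen:
a low-frequency background drives a binary tree of three-wave
interactions among much weaker high modes. On the sphere the background
consists of two harmonics with an explicit ratio of amplitudes, and the
tree consists of integer solutions of \(a^2+b^2=c^2+49\). The same growth
follows on the three-sphere and on the hemisphere with Dirichlet
conditions. On \(\R\times\Sp^2\) we deduce that a generic datum in
\(H^s\), \(s>3/2\), has an unbounded orbit.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

On the unit sphere \(\Sp^2\subset\R^3\) consider
\begin{equation}\label{eq:nls}
 i\partial_tu=-\Delta u+\iota|u|^2u,\qquad u(0)=u_0 ,
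\end{equation}
where \(\Delta\) is the Laplace--Beltrami operator, \(\iota=1\) in the
defocusing case and \(\iota=-1\) in the focusing case. Let \(d\mu\) be
the area measure of total mass one, and put
\(\|u\|_{H^s}\coloneqq\|(1-\Delta)^{s/2}u\|_{L^2(d\mu)}\). A function is
zonal if it depends only on the colatitude \(\theta\). With \(P_n\) the
Legendre polynomials, our notation is
\[
 e_n\coloneqq\sqrt{2n+1}\,P_n(\cos\theta),\qquad
 \lambda_n\coloneqq n(n+1),\qquad
 \widehat u(n,t)\coloneqq\int_{\Sp^2}u(t)\,e_n\,d\mu .
\]
The \(e_n\) form an orthonormal basis of the zonal functions, and
\(-\Delta e_n=\lambda_ne_n\). By conservation of mass and energy, a
solution that is small in \(H^1\) at time zero stays small in \(H^1\),
and it is global \cite{BGT04}. We ask whether smallness in a higher
Sobolev norm gives any bound on that norm at later times. It does not.

\begin{theorem}\label{thm:main}
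Let \(s>1\), \(\delta>0\) and \(K>0\). There are a smooth solution of
\eqref{eq:nls} and a time \(T>0\) such that
\[
 \|u(0)\|_{H^s}<\delta,\qquad \|u(T)\|_{H^s}>K .
\]
\end{theorem}

The next result describes the solution. At time zero, \(2^d\) harmonics
of degree close to \(2^{-d/2}N\) have a common amplitude \(r\). Almost
all of their kinetic energy is later found in the single harmonic of
degree \(N\). The two low harmonics in the datum drive this transfer,
and their moduli hardly change.

\begin{theorem}\label{thm:transfer}
Fix an integer \(d\ge1\) and numbers \(0<\delta_0<1\) and
\(1<\sigma\le2\). Put \(\eta\coloneqq(\sigma-1)/10\) and
\(\Gamma\coloneqq93303/4576\). There are \(Z>0\) and infinitely many odd
integers \(N\) with the following property. One can find distinct odd
integers \(n_1,\dots,n_{2^d}\) with \(|2^{d/2}n_j/N-1|<\delta_0\) such
that, for every \(0<r\le N^{-\sigma}\), the solution with datum
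\begin{equation}\label{eq:datum}
 u_0=rN^{1/2+\eta}\bigl(\sqrt\Gamma\,e_1+e_3\bigr)
      +i\iota r\sum_{j=1}^{2^d}e_{n_j}
\end{equation}
satisfies \(|\widehat u(N,T)|\ge(1-\delta_0)r\) at
\(T\coloneqq Zr^{-2}N^{-\eta}\).
\end{theorem}

Two other compact manifolds are covered by symmetry.

\begin{corollary}\label{cor:other}
Theorem~\ref{thm:main} holds on the round three-sphere. It also holds on
the two-dimensional hemisphere with Dirichlet boundary conditions, for
the Sobolev norms defined by the Dirichlet Laplacian.
\end{corollary}

When a Euclidean direction is added, the growth can be repeated along a
single orbit.

\begin{theorem}\label{thm:generic}
Let \(s>3/2\), and consider \eqref{eq:nls} on \(\R\times\Sp^2\). For a
dense \(G_\delta\) set of data in \(H^s(\R\times\Sp^2)\), the solution is
unbounded in \(H^s\) on its maximal forward interval of existence.
\end{theorem}

Bourgain \cite{B00} asked whether higher Sobolev norms of solutions of
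the periodic Schr\"odinger equation can grow without bound. On the square
torus, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved
the statement of Theorem~\ref{thm:main}, and Guardia and Kaloshin
\cite{GK} estimated the time of growth. Earlier, Kuksin \cite{Kuksin} had
obtained growth from large data. The result of \cite{CKSTT} has been
extended to analytic nonlinearities \cite{GHP}, to certain irrational
tori \cite{GG} and to quasilinear equations \cite{CGIS}. Unbounded orbits
were found by Hani \cite{Hani} for modified equations on \(\T^2\), and by
Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} on \(\R\times\T^2\).
Chen \cite{Chen} has now constructed solutions of the defocusing cubic
equation on \(\T^2\) whose \(H^s\) norm tends to infinity.

All these constructions take place in flat geometry. On curved surfaces
the known results bound the growth from above. Burq, G\'erard and
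Tzvetkov developed the Cauchy theory on compact surfaces \cite{BGT04}. On
\(\Sp^2\) they showed that the flow is uniformly continuous on bounded
sets of \(H^s\), for short times, when \(s>1/4\), and that this fails for
\(0\le s<1/4\) \cite{BGT02,BGT05}. Zhong \cite{Zhong} and Planchon,
Tzvetkov and Visciglia \cite{PTV} proved polynomial upper bounds in time
for higher Sobolev norms on compact surfaces. To our knowledge, it was
open whether small solutions of the cubic equation can grow on the
sphere, or on any other compact surface that is not flat.
Theorem~\ref{thm:main} settles this for the sphere, at every exponent
above the energy space.

The idea we use comes from \cite{Chen}. There a harmonic of a
one-dimensional background solution is tuned in frequency, so that it
completes the resonance of three weak waves whose wave vectors form a
right triangle. The triangles are arranged in a binary tree, which
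carries energy from the leaves to the root. This mechanism, the
three-wave model of Section~\ref{sec:model}, and the small Sobolev cost
of the leaves are Chen's. We need a new background and a new tree,
because the sphere has no dilations and no evident integrable reduction.
Our proofs do not rely on the results of \cite{Chen}.

Chen uses the integrability of the equation on the circle to retain the
outcome of one transfer during all later ones. We have no substitute for
that step on \(\Sp^2\). The existence of a single unbounded orbit on the
sphere itself therefore remains open. We also give no bound for \(T\) in
terms of \(K/\delta\).

\subsection{Strategy of the proof}

On the torus every resonant quadruple has the same coefficient, and a
gauge transformation removes most of the nonlinear frequency shifts. Both
facts fail for zonal harmonics. A mode of degree about \(N\) and
amplitude \(r\) shifts its own frequency by about \(r^2\log N\), while a
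typical exchange among four such modes has rate \(r^2\). The shift thus
tends to destroy the resonance before an exchange takes place.

We get a faster exchange by taking one of the four modes to be \(e_3\),
with a much larger amplitude \(\eps\). The resonance
\(\lambda_a+\lambda_b=\lambda_c+\lambda_3\) reads
\begin{equation}\label{eq:pyth}
 (2a+1)^2+(2b+1)^2=(2c+1)^2+7^2 .
\end{equation}
The three high harmonics focus at the poles, and their interaction
coefficient is of order \(N^{-1/2}\). The exchange rate is then
\(\eps rN^{-1/2}\). With \(\eps=rN^{1/2+\eta}\) it equals \(r^2N^\eta\),
which exceeds \(r^2\log N\). It also exceeds the size \(\eps^4\) of the
next order of averaging, provided \(r\le N^{-\sigma}\) with \(\sigma>1\).

The background itself shifts every frequency by an amount of order
\(\eps^2\), far larger than the exchange rate. All high modes receive
almost the same shift. The resonance therefore survives if \(e_3\)
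receives that shift too. We arrange this by adding \(e_1\) with a
suitable amplitude. It is possible because the mean of \(e_1^2\) against
\(e_3^2\,d\mu\) is \(23/15\), slightly more than its mean \(3/2\) along a
meridian.

Section~\ref{sec:tree} constructs the background and the tree. Rational
rotations of the vector \((2c+1,7)\) solve \eqref{eq:pyth}. The Chinese
remainder theorem makes all the degrees integers, and Hilbert's
irreducibility theorem excludes unwanted resonances.
Section~\ref{sec:insertion} compares the true solution with the tree in
the algebra of absolutely convergent Legendre series.
Section~\ref{sec:cylinder} proves Theorem~\ref{thm:generic}.

\smallskip
\noindent\emph{Conventions.}
We write \(m_n\coloneqq2n+1\), so that \(\|e_n\|_{L^\infty}=\sqrt{m_n}\)
and \(4\lambda_n=m_n^2-1\). The notation \(X\lesssim Y\) or \(X=O(Y)\)
allows a constant depending on \(\sigma\), on \(Z\) and on the shape of
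the tree, but not on \(N\) or \(r\). In Sections~\ref{sec:tree}
and~\ref{sec:insertion}, \(o(1)\) refers to \(N\to\infty\), uniformly in
\(r\). Throughout,
\[
 L\coloneqq(\log N)^{3/2}.
\]

\section{A zonal background and a tree of Pythagorean triangles}\label{sec:tree}

Zonal functions that are odd under reflection in the equator are
preserved by \eqref{eq:nls}. They are spanned by the \(e_n\) with \(n\)
odd, and our solutions will lie in this class.

\subsection{Products of zonal harmonics}

Put \(C(n_1,\dots,n_k)\coloneqq\int e_{n_1}\cdots e_{n_k}\,d\mu\) and
\(\alpha_j\coloneqq4^{-j}\binom{2j}{j}\). The classical product formula
for Legendre polynomials \cite{Adams}, \cite[\S6.8]{AAR} states that
\begin{equation}\label{eq:adams}
 C(a,b,c)=\frac{\sqrt{m_am_bm_c}}{2g+1}\,
   \frac{\alpha_{g-a}\,\alpha_{g-b}\,\alpha_{g-c}}{\alpha_g}
\end{equation}
if \(g\coloneqq(a+b+c)/2\) is an integer with \(g\ge\max(a,b,c)\), and
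that \(C(a,b,c)=0\) otherwise. The expansion
\(e_ae_b=\sum_cC(a,b,c)e_c\) thus has nonnegative coefficients, and every
\(C(n_1,\dots,n_k)\) is nonnegative. Evaluating the expansion at the
north pole gives
\begin{equation}\label{eq:pole}
 \sum_cC(a,b,c)\sqrt{m_c}=\sqrt{m_am_b}.
\end{equation}
It follows that the zonal functions \(y=\sum y_ne_n\) with finite norm
\[
 \|y\|_\A\coloneqq\sum_n\sqrt{m_n}\,|y_n|
\]
form a Banach algebra \(\A\subset L^\infty\). The linear flow is a
strongly continuous group of isometries of \(\A\).

\begin{lemma}\label{lem:coeff}
The following estimates hold.
\begin{enumerate}
\item \(\int|e_ae_be_ce_k|\,d\mu\lesssim\log(2+a)\) for all \(a,b,c,k\).
\item For fixed \(p\),
\[
 C(p,p,n,n)=\mu_p+O(n^{-2}),\qquad
 \mu_p\coloneqq\frac1\pi\int_0^\pi e_p^2\,d\theta .
\]
\item If \(1\le a\le b\) and \(|c-\sqrt{a^2+b^2}|+j\le a/10\), then
\(C(j,a,b,c)\lesssim\sqrt{m_j/a}\).
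\item Fix \(j\). Let \(a,b\to\infty\) with \(c=\sqrt{a^2+b^2}+O(1)\) and
\(j+a+b+c\) even. Then
\[
 C(j,a,b,c)=\frac{2\sqrt{2m_j}}{\pi}\sqrt{\frac{c}{ab}}\,(1+o(1)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Bernstein's inequality \cite[Theorem~7.3.3]{Szego} gives
\(|e_n|\lesssim(\sin\theta)^{-1/2}\), uniformly in \(n\). Use it on three
factors, and use \(|e_a|\lesssim\min(m_a,1/\sin\theta)^{1/2}\) on the
fourth. Since \(d\mu=\frac12\sin\theta\,d\theta\) on zonal functions,
this proves (1).

The recurrence for Legendre polynomials reads
\[
 \cos\theta\,e_n=b_{n+1}e_{n+1}+b_ne_{n-1},\qquad
 b_n=\frac{n}{\sqrt{4n^2-1}}=\frac12+O(n^{-2}).
\]
Hence \(\int\cos^{2k}\theta\,e_n^2\,d\mu=\alpha_k+O(n^{-2})\) for fixed
\(k\). The number \(\alpha_k\) is the mean of \(\cos^{2k}\theta\) on
\([0,\pi]\), and \(e_p^2\) is an even polynomial in \(\cos\theta\). This
proves (2).

For (3) and (4), expand \(e_je_c\) to obtain
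\[
 C(j,a,b,c)=\sum_{|c'-c|\le j}C(j,c,c')\,C(a,b,c').
\]
In (3), the identity \eqref{eq:pole} gives
\(\sum_{c'}C(j,c,c')\lesssim\sqrt{m_j}\). Also
\(-a/10\le c'-b\le0.52\,a\). For the triple \((a,b,c')\), the numbers
\(g-b\) and \(g-c'\) are therefore comparable to \(a\), while \(g-a\),
\(g\) and \(c'\) are comparable to \(b\). Since \(\alpha_k\) is
comparable to \((1+k)^{-1/2}\), formula \eqref{eq:adams} gives
\(C(a,b,c')\lesssim a^{-1/2}\).

In (4), \(\sum_{c'}C(j,c,c')\to\sqrt{m_j}\) by \eqref{eq:pole}, and
\(a+b+c'\) is even whenever \(C(j,c,c')\ne0\). Stirling's formula
\(\alpha_k\sim(\pi k)^{-1/2}\) gives
\[
 C(a,b,c')\sim\frac{\sqrt{2abc'}}{\pi\sqrt{g(g-a)(g-b)(g-c')}} .
\]
By Heron's formula, the square root in the denominator is asymptotic to
\(ab/2\).
\end{proof}

\subsection{A background with two modes}

Averaging \eqref{eq:nls} over the linear flow gives the resonant system
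\begin{equation}\label{eq:resonant}
 i\dot y=\iota\mathcal N_3(y),\qquad
 \mathcal N_3(y)_k\coloneqq
 \sum_{\lambda_a-\lambda_b+\lambda_c=\lambda_k}
       C(a,b,c,k)\,y_a\bar y_by_c .
\end{equation}
More generally, call a monomial
\(y_{a_1}\bar y_{a_2}y_{a_3}\cdots\) \emph{resonant with output \(k\)} if
\(\lambda_{a_1}-\lambda_{a_2}+\lambda_{a_3}-\cdots=\lambda_k\). A
monomial has at most one output. Call it \emph{diagonal} if it equals
\(y_k\) times a product of actions \(I_n\coloneqq|y_n|^2\). From now on
all degrees are odd, and we call \(1\) and \(3\) the background degrees.

\begin{lemma}\label{lem:background}
A resonant monomial of degree three or five in the background variables
alone is diagonal. So is a resonant cubic monomial with exactly two
background factors. Moreover, for \(\Gamma=93303/4576\),
\begin{equation}\label{eq:tuning}
 \Omega\coloneqq2\Gamma\mu_1+2\mu_3=2\Gamma\,C(1,1,3,3)+C(3,3,3,3).
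\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of odd degree are \(2,12,30,56,\dots\). In the first
assertion the signed sum of eigenvalues is \(2+10j\), where
\(-2\le j\le3\) is the number of factors \(y_3\) minus the number of
factors \(\bar y_3\). This is an eigenvalue only for \(j=0,1\), and then
the monomial is diagonal.

In the second assertion let \(n\ge5\) be the remaining input and \(k\)
the output. If that input is conjugated, then
\(\lambda_n+\lambda_k\le24\), which is impossible. Otherwise
\(\lambda_k-\lambda_n\in\{0,\pm10\}\). This forces \(k=n\), and the two
background factors form an action.

Finally \(e_1=\sqrt3\cos\theta\) and
\(e_3=\sqrt7\,(3\cos\theta+5\cos3\theta)/8\). Direct integration gives
\[
 \mu_1=\frac32,\qquad \mu_3=\frac{119}{64},\qquad
 C(1,1,3,3)=\frac{23}{15},\qquad C(3,3,3,3)=\frac{1687}{715}.
\]
So \eqref{eq:tuning} is the equation
\(\Gamma/15=119/32-1687/715=31101/22880\).
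\end{proof}

When \(I_1=\Gamma\eps^2\) and \(I_3=\eps^2\), the identity
\eqref{eq:tuning} says that \(y_3\) rotates at the speed
\(\Omega\eps^2\). By Lemma~\ref{lem:coeff}(2), this is also the limiting
speed of a weak mode of high degree.

\subsection{The arithmetic of the tree}

Let \(\V\) be the vertex set of the full binary tree of depth \(d\). The
children of an internal vertex \(v\) are \(v0\) and \(v1\). Given an
angle \(0<\phi_v<\pi/2\) at each internal vertex, define lengths by
\[
 \ell_{\rm root}\coloneqq1,\qquad
 \ell_{v0}\coloneqq\ell_v\cos\phi_v,\qquad
 \ell_{v1}\coloneqq\ell_v\sin\phi_v .
\]
We add a symbol \(\ast\) to represent the mode \(e_3\), and put
\(\V_\ast\coloneqq\V\cup\{\ast\}\), \(\ell_\ast\coloneqq0\) and
\(n_\ast\coloneqq3\). Two unordered pairs in \(\V_\ast\), with repetition
allowed, are \emph{related} if they are equal, or if they are
\(\{v0,v1\}\) and \(\{v,\ast\}\) for some internal \(v\).

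\begin{proposition}\label{prop:tree}
There are angles \(\phi_v\), arbitrarily close to \(\pi/4\), for which
the \(\ell_v\) are distinct and the following holds. For infinitely many
\(N\) there are odd integers \(n_v=\ell_vN+O(1)\), \(v\in\V\), with
\(n_{\rm root}=N\), such that:
\begin{enumerate}
\item \(\lambda_{n_{v0}}+\lambda_{n_{v1}}=\lambda_{n_v}+\lambda_3\) at
every internal vertex.
\item Suppose \(v,v',w\in\V_\ast\) and \(k\ge0\) satisfy
\(|\lambda_{n_v}+\lambda_{n_{v'}}-\lambda_{n_w}-\lambda_k|\le100\). Then
\(\{v,v'\}\) is related to \(\{w,w'\}\) for some \(w'\in\V_\ast\). If
\(w'\ne\ast\), then \(k=n_{w'}\).
\item Suppose \(p\in\{1,3\}\), \(v\in\V\) and
\(|\lambda_j-\lambda_p|=|\lambda_k-\lambda_{n_v}|\ne0\). Then
\(j\ge N/L\).
\end{enumerate}
\end{proposition}

We use Hilbert's irreducibility theorem \cite[Chapter~9]{Lang} in the
following special case. If a polynomial
\(F\in\Q[X,Y_1,\dots,Y_k]\), \(k\ge0\), is not a square, then
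\(F(x,\cdot)\) is not a square in \(\Q[Y_1,\dots,Y_k]\) for all positive
integers \(x\) outside a set of density zero. Zero counts as a square.

\begin{proof}
\emph{Which combinations are squares.}
Treat the \(t_v\coloneqq\tan(\phi_v/2)\) as indeterminates, so that each
\(\ell_v\) lies in the field \(\Q(t)\) they generate. For
\(v,v',w\in\V_\ast\) put
\[
 F\coloneqq\ell_v^2+\ell_{v'}^2-\ell_w^2 .
\]
We claim that if \(F\) is a square in \(\Q(t)\), then \(F=\ell_{w'}^2\)
for some \(w'\in\V_\ast\) such that \(\{v,v'\}\) and \(\{w,w'\}\) are
related.

The function \(F\) is a polynomial in the variables
\(\zeta_a\coloneqq\cos^2\phi_a\), of degree at most one in each. Fix an
internal vertex \(a\) and write \(F=F_0+F_1\zeta_a\). Then
\[
 (1+t_a^2)^2F=(F_0+F_1)(t_a^4+1)+2(F_0-F_1)t_a^2 .
\]
This polynomial in \(t_a\) can be a square only if \(F_0+F_1=0\) or
\(F_0-F_1=\pm(F_0+F_1)\). So \(F\) is independent of \(\zeta_a\), or
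divisible by \(\zeta_a\), or divisible by \(1-\zeta_a\). Consequently
\(F=\gamma M\), where \(M\) is a product of factors \(\zeta_a\) or
\(1-\zeta_a\) at distinct vertices. These factors are squares in
\(\Q(t)\), so the constant \(\gamma\) is a rational square.

Now give each \(\zeta_a\) the value \(0\) or \(1\). Such a choice selects
a path from the root to a leaf. The polynomial \(\ell_v^2\) equals one if
the path contains \(v\), and zero otherwise. Suppose \(\gamma\ne0\) and
that \(\zeta_a\) occurs in \(M\). At any choice with \(M=1\), changing
\(\zeta_a\) changes \(F\), so the path contains \(a\). The variables at
all ancestors of \(a\) must then occur in \(M\) as well. The vertices
occurring in \(M\) thus form an initial segment of one path, and
\(M=\ell_{w'}^2\) for a vertex \(w'\). The nonzero values of \(F\) at
these choices lie in \(\{-1,1,2\}\), so \(\gamma=1\). If \(\gamma=0\),
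take \(w'=\ast\).

Identify each vertex with the set of leaves below it, and \(\ast\) with
the empty set. We have shown that
\(\mathbf1_v+\mathbf1_{v'}=\mathbf1_w+\mathbf1_{w'}\). Any two of these
sets are nested or disjoint. Such a sum therefore determines its two
terms, except that
\(\mathbf1_{a0}+\mathbf1_{a1}=\mathbf1_a+\mathbf1_\ast\). This proves the
claim.

\smallskip
\noindent\emph{Choice of the angles.}
We give the \(t_v\) rational values one at a time, parents before
children. Let \(D\) be the product of \(2\) and all primes in the
numerators and denominators of the sines and cosines already chosen. Fix
a fraction \(a/b\) near \(\tan(\pi/8)\) and set
\[
 t_v=\frac{Dax}{Dbx+1},
\]
with \(x\) a large integer. This substitution is an invertible change of
variable. By Hilbert's theorem we can choose \(x\) so that each of the
finitely many nonsquare functions \(F\) remains a nonsquare in the
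variables not yet chosen.

At the end, every nonsquare \(F\) has a value that is not a rational
square. In particular the \(\ell_v\) are distinct. Indeed, for \(v\ne w\)
the value of \(\ell_v^2-\ell_w^2\) is either a nonsquare or the square of
a positive length.

\smallskip
\noindent\emph{Integrality.}
Put \(M_{\rm root}\coloneqq2N+1\) and
\[
 M_{v0}\coloneqq M_v\cos\phi_v-7\sin\phi_v,\qquad
 M_{v1}\coloneqq M_v\sin\phi_v+7\cos\phi_v .
\]
Then \(M_{v0}^2+M_{v1}^2=M_v^2+49\), and \(M_v-2\ell_vN\) is independent
of \(N\). Write \(t_v=q/p\) in lowest terms and
\(Q_v\coloneqq p^2+q^2\). Every prime factor of \(D\) divides \(q\). Hence
\(Q_v\) is odd and prime to \(D\), and it is the denominator of
\(\cos\phi_v\) and \(\sin\phi_v\). The \(Q_v\) are pairwise coprime.

At a prime dividing \(Q_v\), the sines and cosines at all other vertices
are integral. So \(M_v\) is integral there, and \(\ell_v\) is a unit.
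Modulo \(Q_v\),
\[
 Q_vM_{v0}\equiv-2q\,(qM_v+7p),\qquad
 Q_vM_{v1}\equiv2p\,(qM_v+7p).
\]
The condition \(qM_v+7p\equiv0\pmod{Q_v}\) fixes one residue class of
\(N\) modulo \(Q_v\). It makes every \(M_w\) integral at the primes
dividing \(Q_v\). By the Chinese remainder theorem, all these conditions
hold on an arithmetic progression of odd \(N\).

Since \(q\) is even, \(\cos\phi_v\equiv1\) and \(\sin\phi_v\equiv0\)
modulo \(4\). Thus every \(M_v\) is congruent to \(3\) modulo \(4\). The
numbers \(n_v\coloneqq(M_v-1)/2\) are odd integers and satisfy (1).

\smallskip
\noindent\emph{Removing a set of density zero.}
The hypothesis of (2) says that
\[
 4(\lambda_{n_v}+\lambda_{n_{v'}}-\lambda_{n_w}+\nu)+1=m_k^2
\]
for some integer \(|\nu|\le100\). The left side is a polynomial in \(N\)
of degree at most two, and the coefficient of \(N^2\) is \(4F\). If \(F\)
is not a rational square, Hilbert's theorem confines \(N\) to a set of
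density zero, which we discard. Otherwise the claim gives \(w'\), and (1)
gives \(|\lambda_k-\lambda_{n_{w'}}|\le100\). For \(w'\ne\ast\) and large
\(N\) this forces \(k=n_{w'}\).

For (3), fix \(p\) and \(v\), and count the \(N\in[X,2X]\) for which it
fails. Put \(q\coloneqq|M_v-m_k|\ge1\), so that
\[
 q\,(M_v+m_k)=|m_j^2-m_p^2| .
\]
Since \(m_j\lesssim X/L\) and \(M_v\) is comparable to \(X\), we get
\[
 q\lesssim X/L^2,\qquad m_j\lesssim\sqrt{qX},\qquad
 m_j^2\equiv m_p^2\pmod q .
\]
Each pair \((q,m_j)\) gives at most two values of \(M_v\), and hence of
\(N\). The congruence has \(O(\tau(q))\) solutions modulo \(q\), where
\(\tau\) is the divisor function, because \(m_p^2\) is a fixed nonzero
integer. The number of bad \(N\) is therefore at most a constant times
\[
 \sum_{q\lesssim X/L^2}\tau(q)\sqrt{X/q}
   \lesssim\frac{X\log X}{L}=o(X).
\]
The progression has positive density, so infinitely many \(N\) remain.
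\end{proof}

\subsection{The three-wave model}\label{sec:model}

By Lemma~\ref{lem:coeff}(4), the triangle at an internal vertex \(v\) has
the coupling
\begin{equation}\label{eq:coupling}
 2C(3,n_{v0},n_{v1},n_v)=N^{-1/2}\bigl(g_v+o(1)\bigr),\qquad
 g_v\coloneqq\frac{4\sqrt{14}}{\pi}
       \sqrt{\frac{\ell_v}{\ell_{v0}\ell_{v1}}}\,.
\end{equation}
Write \(v^-\) for the parent of \(v\) and \(\check v\) for its sibling.
The model is the system
\begin{equation}\label{eq:model}
 \frac{dx_v}{dz}=g_v\,x_{v0}x_{v1}-g_{v^-}\,x_{v^-}\bar x_{\check v},
 \qquad v\in\V .
\end{equation}
The first term is absent at a leaf and the second at the root. We start
from \(x_v(0)=1\) at the leaves and \(x_v(0)=0\) elsewhere.

\begin{lemma}\label{lem:model}
The solution is global and \(|x_v|\le1\). Given \(d\) and
\(\delta_0>0\), there is \(Z>0\) such that
\(|x_{\rm root}(Z)|>1-\delta_0\) whenever all the angles are sufficiently
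close to \(\pi/4\).
\end{lemma}

\begin{proof}
A triangle contributes opposite amounts to the derivatives of \(|x|^2\)
at the parent and at either child. The sum of \(|x_v|^2\) along any path
from the root to a leaf is therefore constant, and it equals one. This
gives the first assertion.

If all angles equal \(\pi/4\), the couplings and the amplitudes depend
only on the distance \(j\) from the root. Denote them by \(G_j>0\) and
\(X_j\). The \(X_j\) are real, and with \(X_{-1}=X_{d+1}=0\),
\[
 X_j'=G_jX_{j+1}^2-G_{j-1}X_{j-1}X_j,\qquad \sum_{j=0}^dX_j^2=1 .
\]
The root amplitude \(X_0\) is nondecreasing from zero, so it is constant
on the \(\omega\)-limit set. That set is invariant. On it the equation
for \(X_0\) gives \(X_1=0\), the equation for \(X_1\) then gives
\(X_2=0\), and so on. Hence \(X_0(z)\to1\). Choose \(Z\) with
\(X_0(Z)>1-\delta_0\), and use continuous dependence on the couplings.
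\end{proof}

\section{Insertion of the tree into the flow on the sphere}\label{sec:insertion}

Fix angles as in Proposition~\ref{prop:tree}, a number \(Z>0\), and
\(1<\sigma\le2\). Let \(N\) run through the integers given by that
proposition. For \(0<r\le N^{-\sigma}\) and \(\eta=(\sigma-1)/10\), put
\[
 \eps\coloneqq rN^{1/2+\eta},\qquad
 \rho\coloneqq\eps rN^{-1/2}=r^2N^\eta,\qquad
 \beta\coloneqq rN^{-1/2-\eta},\qquad T\coloneqq Z/\rho .
\]
Here \(\eps\) is the size of the background and \(\rho\) is the exchange
rate. The number \(\beta\) will bound the modes outside the background
and the tree. Since \(r^2N^2\le N^{-20\eta}\),
\begin{equation}\label{eq:scales}
\begin{gathered}
 \eps^2\le N^{-1-18\eta},\qquad \eps^3\le\beta N^{-16\eta},\qquad
 \eps^4\le\rho N^{-17\eta},\\
 \eps\beta=r^2=\rho N^{-\eta},\qquad \rho\beta=r^3N^{-1/2}.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:insertion}
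Let \(u_0\) be given by \eqref{eq:datum}, where the \(n_j\) are the
degrees of the leaves. For large \(N\), the solution of \eqref{eq:nls} is
smooth on \([0,T]\) and satisfies \(\|u(t)\|_\A\lesssim\eps\) there.
Moreover
\[
 \max_{v\in\V}\ \sup_{0\le t\le T}
 \bigl|\,|\widehat u(n_v,t)|-r\,|x_v(\rho t)|\,\bigr|=o(r).
\]
The same estimates hold for the solution of \eqref{eq:resonant} with this
datum. That solution is supported on
\(S\coloneqq\{1,3\}\cup\{n_v:v\in\V\}\).
\end{proposition}

Since \(\A\) is an algebra, a solution in \(\A\) exists as long as its
norm stays bounded. It is then bounded in \(L^\infty\), so the usual tame
product estimate propagates smoothness. We therefore need only a priori
estimates.

\subsection{The averaged equation}

The next lemma is classical second-order averaging, together with a bound
on the individual coefficients. We identify a zonal function with its
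sequence of coefficients.

\begin{lemma}\label{lem:averaging}
Let \(u\) be a solution of \eqref{eq:nls} that is sufficiently small in
\(\A\), and put \(q\coloneqq e^{-it\Delta}u\). There is \(y\), depending
continuously on time, with \(\|y-q\|_\A\lesssim\|q\|_\A^3\) and
\begin{equation}\label{eq:averaged}
 i\dot y=\iota\mathcal N_3(y)+\mathcal N_5(y)+\mathcal E,\qquad
 \|\mathcal E\|_\A\lesssim\|y\|_\A^7 .
\end{equation}
The map \(\mathcal N_5\) is a sum of resonant quintic monomials. The
coefficient of \(y_{a_1}\bar y_{a_2}y_{a_3}\bar y_{a_4}y_{a_5}\) at the
output \(k\) is real and is \(O(C(a_1,\dots,a_5,k))\).
\end{lemma}

\begin{proof}
We have \(\dot q=X_3(t,q)\), where
\[
 X_3(t,q)_k=-i\iota\sum_{a,b,c}
 e^{-it(\lambda_a-\lambda_b+\lambda_c-\lambda_k)}
 C(a,b,c,k)\,q_a\bar q_bq_c .
\]
This is a bounded cubic map of \(\A\), continuous and \(2\pi\)-periodic
in \(t\). Let \(\langle\,\cdot\,\rangle\) denote the mean in \(t\), so
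that \(\langle X_3\rangle=-i\iota\mathcal N_3\). Let \(Y_3\) be the
primitive in \(t\) of \(X_3-\langle X_3\rangle\) with mean zero. Put
\[
 X_5\coloneqq D\langle X_3\rangle[Y_3]-DY_3[X_3],
\]
where \(D\) is the real differential in \(q\). Let \(Y_5\) be the
primitive of \(X_5-\langle X_5\rangle\) with mean zero. For
\(y\coloneqq q-Y_3(t,q)-Y_5(t,q)\), the chain rule gives
\[
 \dot y=\langle X_3\rangle(y)+\langle X_5\rangle(y)+O(\|y\|_\A^7).
\]
Set \(\mathcal N_5\coloneqq i\langle X_5\rangle\). Taking the mean retains
exactly the resonant monomials.

Apart from the exponentials, \(X_3\) has imaginary coefficients. Those of
\(Y_3\) are obtained by dividing by \(i\) times a nonzero integer, so they
are real and no larger in modulus. Hence \(\mathcal N_5\) has real
coefficients. Each is bounded by a fixed number of sums of the form
\[
 \sum_jC(k,a_1,a_2,j)\,C(j,a_3,a_4,a_5)=C(a_1,\dots,a_5,k),
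\]
up to a permutation of the inputs. Here we used Parseval's identity and
the nonnegativity of the terms.
\end{proof}

Parity is preserved, so \(y\) has only odd degrees. Let \(h\) be the part
of \(y\) with degrees outside \(S\). We work on an interval
\([0,T']\subset[0,T]\) on which
\begin{equation}\label{eq:bootstrap}
 |y_1|,|y_3|\le5\eps,\qquad |y_{n_v}|\le2r\quad(v\in\V),\qquad
 \|h\|_\A\le\beta .
\end{equation}
These inequalities hold strictly at time zero, because \(\sqrt\Gamma<5\)
and \(\|y(0)-u_0\|_\A\lesssim\eps^3=o(\beta)\). They imply
\(\|y\|_\A\lesssim\eps\), since \(rN^{1/2}\le\eps\). We shall improve all
of them.

\subsection{The resonant terms}

A factor of a monomial is a background factor, a tree factor or an
exterior factor, according as its degree lies in \(\{1,3\}\), among the
\(n_v\), or outside \(S\). We divide the right side of
\eqref{eq:averaged} into three groups.

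\smallskip
\noindent\emph{The remainder.}
Let \(\mathcal R\) consist of \(\mathcal E\), the cubic terms with at
least two exterior factors, the quintic terms with at least one exterior
factor, and the other quintic terms with at least three tree factors. By
the algebra property, the first three parts have \(\A\) norms
\(O(\eps^7)\), \(O(\eps\beta^2)\) and \(O(\eps^4\beta)\).

The last part contains a bounded number of monomials, each with a single
output \(k\lesssim N\). In the integral that bounds its coefficient,
apply Lemma~\ref{lem:coeff}(1) to \(e_k\) and three tree factors.
Estimate the other two factors in \(L^\infty\), where each is
\(O(\eps)\) with its amplitude included. Including the weight
\(\sqrt{m_k}\), the result is \(O(\eps^2r^3N^{1/2}\log N)\). By
\eqref{eq:scales},
\begin{equation}\label{eq:remainder}
 \|\mathcal R\|_\A\lesssim\rho\beta N^{-\eta}.
\end{equation}

\smallskip
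\noindent\emph{Terms with no exterior factor.}
Those not in \(\mathcal R\) are cubic, or quintic with at most two tree
factors. If a resonant monomial of this kind has a tree factor, then it
has one or two unconjugated tree factors and at most one conjugated tree
factor. Fill the unused places with \(\ast\) and apply
Proposition~\ref{prop:tree}(2). The background factors and the symbols
\(\ast\) change the signed sum of eigenvalues by less than \(100\).
Together with Lemma~\ref{lem:background}, this leaves the following
possibilities.
\begin{enumerate}
\item[(a)] The monomial is diagonal.
\item[(b)] It is cubic and belongs to the resonance
\(\lambda_{n_{v0}}+\lambda_{n_{v1}}=\lambda_{n_v}+\lambda_3\) at an
internal vertex. Its output is one of these four degrees.
\item[(c)] It is quintic, has one or two tree factors, and its output is
a degree of the tree.
\end{enumerate}
In every case the output lies in \(S\). In particular \(\mathcal N_3\)
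preserves the sequences supported on \(S\).

\smallskip
\noindent\emph{Cubic terms with one exterior factor.}
To measure these terms we flatten the weight of \(\A\) just below the
scale \(N\). Put
\[
 \|h\|_\flat\coloneqq\sum_nw_n|h_n|,\qquad
 w_n\coloneqq
 \begin{cases}\sqrt{m_n},&n<N/L,\\ \sqrt{m_n+N},&n\ge N/L.\end{cases}
\]
Then \(\|h\|_\A\le\|h\|_\flat\lesssim\sqrt L\,\|h\|_\A\).

\begin{lemma}\label{lem:linear}
Let \(\mathcal Lh\) be the sum of the nondiagonal resonant cubic terms
with exactly one exterior factor and with output outside \(S\). Under
\eqref{eq:bootstrap},
\[
 \|\mathcal Lh\|_\flat\lesssim\rho\sqrt L\,\|h\|_\flat .
\]
\end{lemma}

\begin{proof}
Each input degree \(j\notin S\) occurs in a bounded number of these
monomials, and each has one output \(k\). It suffices to bound the
coefficient of \(h_j\) or \(\bar h_j\), multiplied by \(w_k/w_j\).
Resonance gives \(k\lesssim j+N\), so \(w_k\lesssim w_j\) whenever
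\(j\ge N/L\). By Lemma~\ref{lem:background}, no term of \(\mathcal Lh\)
has two background factors.

Suppose there is one background factor, of degree \(p\), and one tree
factor, of degree \(n_v\). The resonance is
\[
 \lambda_j+\lambda_k=\lambda_{n_v}+\lambda_p
 \qquad\text{or}\qquad
 |\lambda_k-\lambda_j|=\lambda_{n_v}-\lambda_p .
\]
In either case \(j'\coloneqq\min(j,k)\) and \(k'\coloneqq\max(j,k)\)
satisfy
\(|\lambda_{j'}-\lambda_p|=|\lambda_{k'}-\lambda_{n_v}|\ne0\).
Proposition~\ref{prop:tree}(3) gives \(j'\ge N/L\). Up to a bounded
error, \(j,k,n_v\) are the sides of a right triangle. By
Lemma~\ref{lem:coeff}(3), the coefficient is
\(O(\eps r\sqrt{L/N})=O(\rho\sqrt L)\), and \(w_k\lesssim w_j\).

Suppose there are two tree factors, of degrees \(n_v\) and \(n_w\). Fix a
small \(c_0>0\) depending only on the lengths. If \(j\ge c_0N\), the
coefficient is \(O(r^2\log N)\) by Lemma~\ref{lem:coeff}(1), and again
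\(w_k\lesssim w_j\).

It remains to treat \(j<c_0N\). The resonance is
\(\lambda_{n_v}+\lambda_{n_w}=\lambda_k+\lambda_j\), or it is
\(\lambda_{n_w}+\lambda_k=\lambda_{n_v}+\lambda_j\). In the second case
\(v\ne w\), because the term is not diagonal. The lengths are distinct,
so for small \(c_0\) the degrees \(n_v,n_w,k\) are all comparable to
\(N\), with constants independent of \(c_0\). They are the sides of a
right triangle up to an error \(O(j)\). Decreasing \(c_0\) if necessary,
we may apply Lemma~\ref{lem:coeff}(3). The coefficient is
\(O(r^2\sqrt{m_j/N})\), while \(w_k/w_j\lesssim\sqrt{N/m_j}\). Since
\(r^2\log N=o(\rho)\), the lemma follows.
\end{proof}

\subsection{Comparison with the model}

\begin{proof}[Proof of Proposition~\ref{prop:insertion}]
\emph{The exterior modes.}
Outside \(S\), equation \eqref{eq:averaged} reads
\[
 i\dot h_k=\omega_k(t)h_k+\iota(\mathcal Lh)_k+\mathcal R_k ,
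\]
where the real numbers \(\omega_k(t)\) collect the diagonal terms. They
do not affect \(|h_k|\). Lemma~\ref{lem:linear}, the bound
\eqref{eq:remainder} and Gronwall's inequality give
\[
 \|h(t)\|_\A\le\|h(t)\|_\flat
 \lesssim e^{O(\sqrt L)}\sqrt L\,\bigl(\eps^3+\beta N^{-\eta}\bigr)
 =o(\beta),
\]
because \(\sqrt L=(\log N)^{3/4}\).

\smallskip
\noindent\emph{The background.}
Consider an output \(p\in\{1,3\}\). The terms of type (b) are
\(O(r^3N^{-1/2})=O(\rho\beta)\) by \eqref{eq:coupling}.

A resonant cubic term with one exterior factor and output \(p\) must have
two tree factors. Indeed, Lemma~\ref{lem:background} excludes the case of
no tree factor. With one tree factor, the exterior eigenvalue would lie
within \(24\) of some \(\lambda_{n_v}\), which is impossible. Since
\(C(p,n_v,n_w,j)\lesssim\sqrt{m_j}\), these terms are \(O(r^2\beta)\).

The diagonal cubic terms with tree factors, and the diagonal quintic
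terms, are real multiples of \(y_p\). The multipliers are \(O(r^2)\) and
\(O(\eps^4)\), and \(\eps^4\le r^2\) by \eqref{eq:scales}. Writing \(p'\)
for the other background degree, we obtain
\begin{equation}\label{eq:pump}
 i\dot y_p=\iota\bigl(C(p,p,p,p)I_p+2C(1,1,3,3)I_{p'}+\nu_p(t)\bigr)y_p
   +O(\rho\beta),
\end{equation}
with \(\nu_p\) real and \(O(r^2)\).

Thus \(|y_p|\) changes by \(O(\beta)\) on \([0,T']\). Since
\(\eps\beta=r^2\),
\begin{equation}\label{eq:actions}
 I_1=\Gamma\eps^2+O(r^2),\qquad I_3=\eps^2+O(r^2).
\end{equation}
By \eqref{eq:tuning}, the bracket in \eqref{eq:pump} equals
\(\Omega\eps^2+O(r^2)\) when \(p=3\). As \(r^2T=o(1)\) and
\(\beta=o(\eps)\), it follows that
\begin{equation}\label{eq:phase}
 y_3(t)=\eps\,e^{-i\iota\Omega\eps^2t}\,(1+o(1)).
\end{equation}

\smallskip
\noindent\emph{The tree.}
Consider an output \(n_v\). The diagonal cubic terms with background
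factors equal \(\iota y_{n_v}\) times
\[
 2\sum_{p=1,3}C(p,p,n_v,n_v)I_p
   =\Omega\eps^2+O(r^2+\eps^2N^{-2})=\Omega\eps^2+o(\rho).
\]
Here we used Lemma~\ref{lem:coeff}(2), \eqref{eq:tuning} and
\eqref{eq:actions}. The remaining terms that are not of type (b) have the
following sizes.
\begin{itemize}
\item Diagonal cubic terms with three tree factors are \(O(r^3\log N)\).
\item Quintic terms with one or two tree factors are \(O(\eps^4r)\).
\item Cubic terms with one exterior factor contain a tree factor, by
Lemma~\ref{lem:background}. They are \(O(\eps\beta r)\).
\item The remainder is \(O(\rho\beta)\).
\end{itemize}
For the second and third bounds, estimate \(e_{n_v}\) and one tree factor
in \(L^2\), and all other factors in \(L^\infty\). By \eqref{eq:scales},
each of the four quantities is \(o(\rho r)\). Hence
\[
\begin{aligned}
 i\dot y_{n_v}={}&\iota\Omega\eps^2y_{n_v}
   +2\iota\,C(3,n_{v0},n_{v1},n_v)\,y_{n_{v0}}y_{n_{v1}}\bar y_3\\
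  &+2\iota\,C(3,n_v,n_{\check v},n_{v^-})\,
       y_{n_{v^-}}\bar y_{n_{\check v}}\,y_3+o(\rho r),
\end{aligned}
\]
with the same omissions at the leaves and the root as in
\eqref{eq:model}.

Write
\(y_{n_v}(t)=i\iota r\,e^{-i\iota\Omega\eps^2t}\,\tilde x_v(\rho t)\). By
\eqref{eq:phase} the exponentials cancel. By \eqref{eq:coupling} and
\(\rho=\eps rN^{-1/2}\),
\[
 \frac{d\tilde x_v}{dz}=g_v\,\tilde x_{v0}\tilde x_{v1}
   -g_{v^-}\,\tilde x_{v^-}\overline{\tilde x_{\check v}}+o(1),
 \qquad \tilde x_v(0)=x_v(0)+o(1).
\]
Gronwall's inequality gives \(\tilde x_v=x_v+o(1)\), uniformly for
\(0\le z\le\rho T'\).

Since \(|x_v|\le1\), we have improved every inequality in
\eqref{eq:bootstrap}. By continuity they hold on all of \([0,T]\).
Finally \(|\widehat u(n_v,t)|=|y_{n_v}(t)|+O(\eps^3)\), and
\(\eps^3=o(r)\). For the resonant system the same argument applies with
\(h\), \(\mathcal N_5\) and \(\mathcal E\) equal to zero.
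\end{proof}

\subsection{Choosing the depth and the amplitude}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Take \(Z\) from Lemma~\ref{lem:model}. Choose the angles in
Proposition~\ref{prop:tree} so close to \(\pi/4\) that the lemma applies
and that \(|2^{d/2}\ell_v-1|<\delta_0\) at every leaf. The conclusion
follows from Proposition~\ref{prop:insertion} for large \(N\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix \(1<\sigma<\min(s,2)\) and \(\delta_0=1/2\). Apply
Theorem~\ref{thm:transfer} with \(r\coloneqq2KN^{-s}\), which is at most
\(N^{-\sigma}\) for large \(N\). Then
\[
 \|u(T)\|_{H^s}>N^s|\widehat u(N,T)|\ge K .
\]
For large \(N\), each leaf has \(1+\lambda_{n_j}\le4\cdot2^{-d}N^2\).
Since \(\eps\to0\),
\[
 \|u_0\|_{H^s}\le2^{s+1}K\,2^{-d(s-1)/2}+o(1).
\]
Choose \(d\) so that the first term is less than \(\delta\), and then
take \(N\) large.
\end{proof}

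\begin{proof}[Proof of Corollary~\ref{cor:other}]
The \(e_n\) of odd degree restrict to orthogonal Dirichlet eigenfunctions
of the northern hemisphere. Our solutions therefore restrict to solutions
of the Dirichlet problem, and their Sobolev norms change by a fixed
factor.

The Hopf map \(\pi:\Sp^3\to\Sp^2\) between unit spheres preserves the
normalized measures, and
\(\Delta_{\Sp^3}(f\circ\pi)=4(\Delta f)\circ\pi\). Thus
\(2u(4t)\circ\pi\) solves the equation on \(\Sp^3\). Its \(H^s\) norm is
comparable to that of \(u(4t)\), with constants depending only on \(s\).
\end{proof}

\section{Unbounded trajectories on \texorpdfstring{\(\R\times\Sp^2\)}{R x S2}}\label{sec:cylinder}

We pass from finite growth to unbounded orbits in two steps. First we
attach a slowly varying envelope to a solution of the resonant system, in
the spirit of \cite{HPTV}. Then we use a Baire category argument, as
proposed by Hani \cite{Hani}. Write \(\xi\) for the variable in \(\R\).
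For \(s>3/2\) the space \(H^s(\R\times\Sp^2)\) is an algebra. The
equation is therefore locally well posed there, and a solution continues
as long as its norm is bounded.

\begin{lemma}\label{lem:cylinder}
For \(s>3/2\), the conclusion of Theorem~\ref{thm:main} holds on
\(\R\times\Sp^2\).
\end{lemma}

\begin{proof}
Apply the proof of Theorem~\ref{thm:main} to the resonant system, using
the last part of Proposition~\ref{prop:insertion}. It gives a nonzero
solution \(y\) of \eqref{eq:resonant}, with finitely many modes, and a
time \(\tau_*\) such that
\[
 \|y(\tau_*)\|_{H^s(\Sp^2)}\ge\frac{4K}{\delta}\,\|y(0)\|_{H^s(\Sp^2)} .
\]
This solution is now fixed, and constants may depend on it.

Take a smooth function \(0\le\chi\le1\), equal to one on \([-1,1]\) and
supported in \([-2,2]\). Put
\(b\coloneqq\delta/(4\|y(0)\|_{H^s(\Sp^2)})\). For small \(\kappa>0\)
define
\[
 \chi_\kappa(\xi)\coloneqq\kappa\,\chi(\kappa^2\xi/b^2),\qquad
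 W(t,\xi)\coloneqq\chi_\kappa(\xi)\,e^{it\Delta_{\Sp^2}}
      y\bigl(\chi_\kappa(\xi)^2t\bigr)
\]
on \(0\le t\le T\coloneqq\tau_*\kappa^{-2}\). Every spatial derivative of
\(W\) is pointwise \(O(\kappa)\), and \(\partial_\xi^2W=O(\kappa^5)\).
The support has measure \(O(\kappa^{-2})\).

When \(W\) is inserted in the equation, the resonant cubic terms cancel
by \eqref{eq:resonant}. The nonresonant ones form a finite sum of terms
\[
 \iota\chi_\kappa^3\,f(\chi_\kappa^2t)\,e^{-i(\lambda_k+D)t}e_k ,
\]
with \(f\) smooth and \(D\) a nonzero integer. Let \(W_1\) be the sum of
these terms, each divided by its \(D\). Then \(W+W_1\) solves the
equation with an error that is pointwise \(O(\kappa^5)\), together with
its spatial derivatives. For a fixed integer \(j\ge s\), this error is
\(O(\kappa^4)\) in \(H^j\), and \(\|W_1\|_{H^j}=O(\kappa^2)\).

Let \(u\) be the solution with datum \(W(0)+W_1(0)\), and put
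\(E(t)\coloneqq\|u-W-W_1\|_{H^j}\). Duhamel's formula gives
\[
 E(t)\lesssim\int_0^t\bigl(\kappa^4+\kappa^2E+\kappa E^2+E^3\bigr)\,dt' .
\]
As long as \(E\le\kappa\), Gronwall's inequality yields
\(E=O(\kappa^2)\). For small \(\kappa\) this bound therefore holds on all
of \([0,T]\). As \(\kappa\to0\),
\[
 \|u(0)\|_{H^s}\le2b\,\|y(0)\|_{H^s(\Sp^2)}+o(1)<\delta ,
\]
while restriction to \(|\xi|\le b^2\kappa^{-2}\) gives
\[
 \|u(T)\|_{H^s}\ge\sqrt2\,b\,\|y(\tau_*)\|_{H^s(\Sp^2)}-o(1)>K .
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For a positive integer \(B\), let \(\mathcal F_B\) be the set of data
whose solution exists for all \(t\ge0\) and has \(H^s\) norm at most
\(B\). It is closed, by the local theory. Every datum with a bounded
maximal solution lies in some \(\mathcal F_B\). By Baire's theorem it
suffices to show that \(\mathcal F_B\) has empty interior.

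Let \(u\) be a solution with \(u(0)\in\mathcal F_B\), and let
\(\delta>0\). Lemma~\ref{lem:cylinder} gives a solution \(w\) on an
interval \([0,T]\) with \(\|w(0)\|_{H^s}<\delta\) and
\(\|w(T)\|_{H^s}>3B\). Let \(w_a\) be its translate by \(a\) in \(\xi\).

The orbits \(u([0,T])\) and \(w([0,T])\) are compact in \(H^s\). They can
be approximated uniformly by functions supported in a fixed compact set.
The mixed terms in \(|u+w_a|^2(u+w_a)\) therefore tend to zero in
\(C([0,T],H^s)\) as \(a\to\infty\). By the algebra property and
Gronwall's inequality, the solution with datum \(u(0)+w_a(0)\) exists on
\([0,T]\) for large \(a\), and its distance from \(u+w_a\) tends to zero.
Its norm at time \(T\) then exceeds \(B\). So this datum lies outside
\(\mathcal F_B\), and it is within \(\delta\) of \(u(0)\).
\end{proof}

\end{document}
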